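# Fusion rules are polyhedral exactly in types A and C

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bégin, Cummins and Mathieu conjectured that the fusion coefficients of an affine Lie algebra count the integer solutions of finitely many homogeneous linear inequalities. Manon proposed to obtain such rules from toric degenerations of the algebra of conformal blocks. We settle both problems for every simple, simply connected group. The rule and the degeneration exist for $SL_n$ and $Sp_{2n}$, and for no other group.

## 1. Introduction

Let $G$ be a simple, simply connected complex group with weight lattice $\Lambda$, simple roots $\alpha_1,\dots,\alpha_r$ and highest root $\theta$. Put $\alpha_0=-\theta$. At level $\ell$, the labels of a weight $\lambda$ are
$$\lambda_i=\langle\lambda,\alpha_i^\vee\rangle\quad(1\le i\le r),\qquad \lambda_0=\ell-\langle\lambda,\theta^\vee\rangle .$$
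Call $\tau=(\lambda,\mu,\nu,\ell)\in\Lambda^3\times\mathbb Z$ *admissible* if all labels of $\lambda,\mu,\nu$ are nonnegative.

For admissible $\tau$, let $B_\tau$ be the space of level $\ell$ conformal blocks on the three-pointed line with weights $\lambda,\mu,\nu^*$. Otherwise put $B_\tau=0$. The dimension $N(\tau)=\dim B_\tau$ is a *fusion coefficient*. The sum $B=\bigoplus_\tau B_\tau$ is the *algebra of conformal blocks*, and
$$M_\tau=\operatorname{Proj}\bigoplus_{k\ge0}B_{k\tau}$$
is the corresponding coarse moduli space of parabolic $G$-bundles [M1].

### The problem and previous results

For large $\ell$, the number $N(\tau)$ is a tensor product multiplicity. Berenstein and Zelevinsky [BZ] expressed these multiplicities as lattice point counts for every $G$. The "Fundamental conjecture" of Bégin, Cummins and Mathieu [BCM, §3] asserts that the same is possible at finite level, using homogeneous linear inequalities that involve $\ell$.

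Manon [M1] proposed the geometric counterpart: degenerate conformal block algebras to algebras of normal affine semigroups. He reduced this problem for all curves to the three-point algebra $B$.

The earlier results are as follows.

* Systems of inequalities were given for $SL_2$, $SL_3$, $SL_4$ and $Sp_4$ in [BCM]; see also [RW].
* Manon constructed toric degenerations for $SL_2$ [M1] and $SL_3$ [M2].
* In type A, François and Tarrago [FT] count fusion coefficients using a finite union of polytopes.
* The recent preprint [T] treats three-point blocks in type A using theta bases. I have not seen its full text, and I claim no priority in type A.

### Results

**Theorem 1.** *The following are equivalent.*

1. *$G$ is isomorphic to $SL_n$ or $Sp_{2n}$.*
2. *For some $d$ there is a rational polyhedral cone $\mathcal F\subset\mathbb R^d\times\Lambda_{\mathbb R}^3\times\mathbb R$ such that $N(\tau)=\#\{m\in\mathbb Z^d:(m,\tau)\in\mathcal F\}$ for all $\tau$.*
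3. *$B$ has a flat, $(\Lambda^3\times\mathbb Z)$-graded degeneration to the algebra of a graded normal affine semigroup.*
4. *Every nonempty $M_\tau$ has a toric degeneration: a flat projective family over a smooth curve with one fibre a normal toric variety and all other closed fibres isomorphic to $M_\tau$.*

The obstruction is the same in all remaining types.

**Theorem 2.** *Let $G$ have type $B_n$ ($n\ge3$), $D_n$ ($n\ge4$), $E_6$, $E_7$, $E_8$, $F_4$ or $G_2$. There are admissible $\tau_1,\tau_2$ such that*
$$N(k\tau_1)=\frac{2k+1+3(-1)^k}{4}\quad(k\ge0),\qquad M_{\tau_2}\cong(\mathbb P^1\times\mathbb P^1)/\Gamma,$$
*where the Klein four-group $\Gamma\subset PGL_2$ acts diagonally. This sequence does not count the lattice points in the dilates of any convex set, and this surface has no toric degeneration.*

The new results are the positive answer for all symplectic groups, the negative answer in every type other than A and C, and the general criterion in Theorem 3. Corollary 8 extends the positive answer to every genus. Our cone is defined explicitly by leading monomials, but we do not give a closed list of its facets.

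### Method

The view of boundary divisors as half-spaces comes from the polyptych lattices of Escobar, Harada and Manon [EHM]. They begin with an affine variety carrying a valuation that attains *every* element of a lattice, which they call a detropicalization. Boundary divisors then become half-spaces, and the resulting polytope gives a toric degeneration of a compactification. In their Gorenstein–Fano case, all the half-spaces have height one.

Their construction takes a dual polyptych lattice and an adapted basis as input. Our hypothesis resembles their surjectivity. We arrange that, after inverting one element whose leading exponent is a distinguished point $c$, every lattice point is a leading exponent. Equivalently, $c$ is interior to the cone of leading exponents. The Frobenius trace then forces this cone to be cut out by finitely many half-spaces of height one.

The use of the trace together with leading terms follows Knutson [K]. Step 4 below is a Diophantine approximation argument of the kind familiar from the minimal model program. Section 5 uses the stabilization of branching multiplicities for symmetric pairs, which goes back to Wallach [W]; we prove the form we need. Kahle and Michałek [KM] used stretched multiplicities to rule out polytope formulas for plethysm.

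## 2. A criterion for normal toric initial algebras

Grade $A=\mathbb Q[x_1,\dots,x_d]$ by a lattice, so that the variables are homogeneous and the graded pieces are finite-dimensional. Fix a term order, and let $\operatorname{in}(f)\in\mathbb Z^d$ denote the leading exponent of $f\ne0$.

A *coordinate derivation* is a homogeneous derivation of $A$ that equals $\partial/\partial y_1$ for some $y_1,\dots,y_d$ with $A=\mathbb Q[y_1,\dots,y_d]$. Let $\partial_1,\dots,\partial_q$ be coordinate derivations, each with its own coordinate system. Put
$$\deg_jf=\max\{a:\partial_j^af\ne0\}.$$
This is the $y_1$-degree of $f$ in the $j$-th system. Define the semigroup
$$S=\{(\operatorname{in}f,a)\in\mathbb Z^d\times\mathbb Z^q: f\neq0,\ \deg_jf\le a_j\text{ for all }j\}$$
and the point $c=(1,\dots,1;2,\dots,2)$. Since the $\partial_j$ are homogeneous, homogeneous $f$ suffice in the definition of $S$.

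**Theorem 3.** *Suppose there are $k\ge1$ and $f\in A$ with*
$$\operatorname{in}f=(k,\dots,k),\qquad \deg_jf<2k\quad\text{for all }j.$$
*Then $S$ is the set of lattice points of a rational polyhedral cone. This cone is cut out by integral linear forms that take the value $1$ at $c$.*

*Proof.* Let $D=d+q$, and let $C\subset\mathbb R^D$ be the closed convex cone generated by $S$. The semigroup contains each $(0,e_j)$, and it contains $(e_i,a)$ for large $a$. So it generates $\mathbb Z^D$ as a group.

**Step 1: $c$ is interior to $C$.** By hypothesis $kc-\sum_j(0,e_j)\in S$, so $c\in C$. Let $\varphi$ be a linear form that is nonnegative on $C$ and vanishes at $c$. Then $\varphi(0,e_j)=0$ for all $j$. Hence $\varphi(e_i,0)=\varphi(e_i,a)\ge0$ for all $i$. These $d$ numbers sum to $\varphi(c)=0$. Thus $\varphi=0$, and $c$ lies on no supporting hyperplane.

**Step 2: if $z\in\mathbb Z^D\cap\operatorname{int}C$, then $z-c\in S$.** Write $z-c=(m,a)$. Choose a finite set $S_0\subset S$ that generates the group $\mathbb Z^D$ and whose cone has $z$ in its interior. The semigroup generated by $S_0$ contains all lattice points in some translate of its cone. For all large primes $p$, it therefore contains $pz-c$.

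Represent the elements of $S_0$ by homogeneous polynomials. For large $p$, these polynomials reduce modulo $p$ with unchanged leading exponents. The $q$ coordinate changes and their inverses also reduce modulo $p$. A suitable product of the reduced polynomials is a homogeneous $F\in\mathbb F_p[x]$ with
$$\operatorname{in}F=pm+(p-1)\mathbf 1,\qquad y_1\text{-degree of }F\text{ in the }j\text{-th system}\ \le\ pa_j+2p-2,$$
where $\mathbf 1=(1,\dots,1)$.

Let $\operatorname{Tr}$ be the $\mathbb F_p$-linear map that sends $x^{pu+(p-1)\mathbf1}$ to $x^u$ and all other monomials to zero. The map $F\,dx\mapsto\operatorname{Tr}(F)\,dx$ is the Cartier operator on top forms, which is independent of coordinates [BK, §1.3]. A polynomial coordinate change has constant Jacobian in $\mathbb F_p^\times$. So $\operatorname{Tr}$ is given by the same formula in each of our coordinate systems.

In the $x$-coordinates, the formula shows that $\operatorname{Tr}F$ is nonzero and homogeneous, with leading exponent $m$. In the $j$-th system, any exponent $b$ of $y_1$ in $\operatorname{Tr}F$ satisfies
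$$pb+p-1\le pa_j+2p-2.$$
Hence $b\le a_j$.

Now consider the following conditions on a polynomial in the graded piece of $x^m$:

* its leading term is $x^m$;
* for every $j$, its $y_1$-degree in the $j$-th system is at most $a_j$.

They form a finite system of inhomogeneous linear equations over $\mathbb Q$, independent of $p$. We have solved this system modulo every large prime, so it is solvable over $\mathbb Q$. Thus $(m,a)\in S$.

**Step 3: $S=C\cap\mathbb Z^D$.** If $z\in C\cap\mathbb Z^D$, then $z+c$ is interior by Step 1. Step 2 gives $z\in S$.

**Step 4: $C$ is rational polyhedral.** Let $z$ be a boundary point at which $C$ has a unique supporting hyperplane $\{\varphi=0\}$, normalized by $\varphi(c)=1$. We claim that $\varphi$ is integral. If it is not, subtracting a multiple of $c$ from a suitable lattice point gives $y\in\mathbb Z^D$ with $0<\varphi(y)<1$.

The ray $y+\mathbb R_{\ge0}z$ meets $\operatorname{int}C$. Otherwise some nonzero linear form would be nonnegative on $C$ and nonpositive on the ray. That form would vanish at $z$, so it would be a positive multiple of $\varphi$, contradicting $\varphi(y)>0$. It follows that $C$ contains a ball of fixed radius around $y+tz$ for all large $t$.

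By Dirichlet's approximation theorem, there are arbitrarily large $t$ for which $tz$ is arbitrarily close to a lattice point $z'$. For such a choice,
$$y+z'\in\operatorname{int}C,\qquad \varphi(y+z')<1.$$
But Step 2 gives $y+z'-c\in C$, so $\varphi(y+z')\ge1$. This contradiction proves the claim.

Since $c$ is interior, the forms that are nonnegative on $C$ and equal $1$ at $c$ form a bounded set. Only finitely many of them are integral. Finally, a full-dimensional closed convex set is the intersection of its supporting half-spaces at those points where the supporting hyperplane is unique [R, Theorem 18.8]. ∎

## 3. Conformal blocks as polynomials

Let $V_\mu$ be the irreducible representation of highest weight $\mu$, and give $\bigoplus_\mu V_\mu$ the Cartan product. Let $\mathfrak s\cong\mathfrak{sl}_2$ be the subalgebra generated by the root vectors $e_{\pm\theta}$. For admissible $\tau$, put
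$$W_\tau=\{v\in V_\mu\text{ of weight }\nu-\lambda:\ e_{\alpha_i}^{\lambda_i+1}v=0\text{ for }0\le i\le r\}.$$

We use two known facts.

**(a)** $B_\tau$ is the space of invariant forms on $V_\lambda^*\otimes V_\mu^*\otimes V_\nu$ that vanish on each product of $\mathfrak s$-isotypic components whose three highest weights sum to more than $2\ell$ [B, Proposition 4.3]. Multiplication in $B$ is induced by the Cartan product [M1, §2].

**(b)** $\dim W_\tau=N(\tau)$. This was conjectured by Walton and proved by Feingold and Fredenhagen [FF, §6].

**Lemma 4.** *$B\cong\bigoplus_\tau W_\tau$ as graded algebras.*

*Proof.* Choose lowest weight vectors $u^-\in V_\lambda^*$ and highest weight vectors $u^+\in V_\nu$, compatibly with Cartan products. Send $\phi\in B_\tau$ to
$$v=\phi(u^-,\,\cdot\,,u^+)\in V_\mu.$$
This map is multiplicative. It is injective because $u^-\otimes u^+$ generates $V_\lambda^*\otimes V_\nu$.

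The vector $v$ has weight $\nu-\lambda$. For $i\ge1$, the operator $e_{\alpha_i}^{\lambda_i+1}$ kills $u^-\otimes u^+$, hence also $v$.

For $i=0$, put $p=\langle\lambda,\theta^\vee\rangle$ and $p'=\langle\nu,\theta^\vee\rangle$. By (a), $v$ lies in $\mathfrak s$-components of highest weight at most $2\ell-p-p'$. Its $\theta^\vee$-weight is $p'-p$, so $e_{-\theta}^{\ell-p+1}v=0$.

Thus $v\in W_\tau$, and (b) gives surjectivity. ∎

Now choose a *second* positive system $\Phi'$. Let $\beta_1,\dots,\beta_r$ be its simple roots, $\rho'$ its Weyl vector and $U$ its maximal unipotent subgroup. The polynomial ring $\mathbb Q[U]$ is graded by the root lattice, with one coordinate of each weight $\gamma\in\Phi'$.

For $\gamma\in\Phi'$, define $\deg^L_\gamma f$ and $\deg^R_\gamma f$ to be the degrees in $t$ of $f(\exp(te_\gamma)u)$ and $f(u\exp(te_\gamma))$. These degrees come from coordinate derivations. Indeed, the product of the root subgroups in any order gives polynomial coordinates on $U$, and we may put $\gamma$ first or last.

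Let $\mu'$ be the $\Phi'$-dominant conjugate of $\mu$. It depends linearly on $\mu$. Choose $\xi_\mu\in V_\mu^*$ of weight $-\mu'$, compatibly with Cartan products, and put
$$f_v(u)=\xi_\mu(uv)\qquad(v\in V_\mu,\ u\in U).$$
The map $v\mapsto f_v$ is multiplicative. It identifies $V_\mu$ with
$$\{f\in\mathbb C[U]:\deg^L_{\beta_i}f\le\langle\mu',\beta_i^\vee\rangle\text{ for }1\le i\le r\}.$$
This is dual to the standard presentation of $V_\mu^*$ over $\operatorname{Lie}U$, with generator $\xi_\mu$ and relations $e_{\beta_i}^{\langle\mu',\beta_i^\vee\rangle+1}\xi_\mu=0$.

For $0\le i\le r$, let $\gamma_i$ be whichever of $\pm\alpha_i$ lies in $\Phi'$. Put $b_i=\lambda_i$ if $\gamma_i=\alpha_i$, and $b_i=\nu_i$ otherwise. A vector $v$ of weight $\nu-\lambda$ has $\alpha_i^\vee$-weight $\nu_i-\lambda_i$, so
$$e_{\alpha_i}^{\lambda_i+1}v=0\iff e_{-\alpha_i}^{\nu_i+1}v=0.$$
Both conditions say that $v$ lies in $\mathfrak{sl}_2$-components of highest weight at most $\lambda_i+\nu_i$.

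Consequently $W_\tau$ is the space of polynomials of weight $\mu'+\lambda-\nu$ that satisfy
$$\deg^L_{\beta_i}f\le\langle\mu',\beta_i^\vee\rangle\quad(1\le i\le r),\qquad \deg^R_{\gamma_i}f\le b_i\quad(0\le i\le r).\tag{1}$$
Write $a(\tau)\in\mathbb Z^{2r+1}$ for this list of bounds. It is linear in $\tau$.

Let $\rho$ be the Weyl vector of the original positive system. For $\eta$ in its Weyl orbit, let $v_\eta\in V_\rho$ be a rational extremal vector of weight $\eta$. Define
$$s=f_{v_\rho}f_{v_{-\rho}},\qquad s'=f_{v_{\rho'}}f_{v_{-\rho'}}.$$

**Proposition 5.** *Suppose that $\Phi'$, homogeneous coordinates on $U$ and a term order satisfy:*

* *(i) $|\langle\rho',\alpha_i^\vee\rangle|\le2$ for $1\le i\le r$, and $|\langle\rho',\theta^\vee\rangle|=1$;*
* *(ii) $\operatorname{in}s=\operatorname{in}s'=(1,\dots,1)$.*

*Then statements 2, 3 and 4 of Theorem 1 hold for $G$.*

*Proof.* Each $f_{v_\eta}$ has degree $\deg^L_{\beta_i}$ at most $1$, and $f_{v_{\rho'}}$ is constant. Since $v_\eta$ is extremal,
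$$\deg^R_\gamma f_{v_\eta}=\max(0,-\langle\eta,\gamma^\vee\rangle).$$
Put $b=\langle\rho,\theta^\vee\rangle\ge1$. Using (i), we obtain the following upper bounds.

| | $\deg^L_{\beta_i}$ | $\deg^R_{\gamma_i}$, $i\ge1$ | $\deg^R_{\gamma_0}$ |
|---|---|---|---|
| $s$ | $2$ | $1$ | $b$ |
| $s'$ | $1$ | $2$ | $1$ |
| $s(s')^b$ | $b+2$ | $2b+1$ | $2b$ |

By (ii), the polynomial $s(s')^b$ satisfies the hypothesis of Theorem 3 with $k=b+1$, for the $2r+1$ degrees in (1). Let $C$ be the resulting cone, and let $\operatorname{wt}(m)$ be the weight of $x^m$. The conditions
$$\lambda_i,\mu_i,\nu_i\ge0\ \ (0\le i\le r),\qquad \operatorname{wt}(m)=\mu'+\lambda-\nu,\qquad(m,a(\tau))\in C$$
define a rational polyhedral cone $\mathcal F$ in the variables $(m,\tau)$. Its lattice points over $\tau$ are exactly the leading exponents of $W_\tau$, so there are $N(\tau)$ of them. This proves statement 2.

The lattice points of $\mathcal F$ form a normal affine semigroup $\Sigma$. By Lemma 4, $B$ embeds in $\mathbb C[U][\Lambda^3\times\mathbb Z]$ with initial algebra $\mathbb C[\Sigma]$. A finitely generated initial algebra is the special fibre of a flat family over $\mathbb A^1$ whose other fibres are the original algebra, and this family respects the grading [CHV]. This proves statement 3. Taking Proj of the part of the family in degrees $k\tau$, $k\ge0$, proves statement 4. ∎

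The cone $\mathcal F$ is stable under increasing $\ell$. Letting $\ell\to\infty$ shows that its inequalities not involving $\ell$ give a rule for tensor product multiplicities, as the formulation in [BCM] requires.

## 4. The groups $SL_n$ and $Sp_{2n}$

Let $n\ge2$. Take $\Phi'$ to be the usual positive system, so that $\rho'=(n,n-1,\dots,1)$, up to a common shift in type A.

The positive system defining the fusion rule may be any Weyl conjugate of $\Phi'$. We choose it using the permutation
$$\pi=(n,\ n-2,\ n-4,\ \dots,\ n-3,\ n-1).$$
This lists the numbers with the parity of $n$ in decreasing order, then the others in increasing order. For $n=6$ it is $(6,4,2,1,3,5)$. Put
$$\alpha_i=\varepsilon_{\pi_i}-\varepsilon_{\pi_{i+1}}\quad(1\le i<n),\qquad\text{and in type C also}\quad\alpha_n=2\varepsilon_{\pi_n}.$$

Consecutive entries of $\pi$ differ by at most $2$. In type A, $\theta^\vee=\varepsilon_n-\varepsilon_{n-1}$. In type C, $\alpha_n^\vee=\varepsilon_{n-1}$ and $\theta^\vee=\varepsilon_n$. So condition (i) holds. It remains to check (ii).

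### Coordinates and term order

In type A, the group $U$ consists of the upper unitriangular matrices $g$, with coordinates $g_{ij}$ for $i<j$. In type C, it consists of the matrices
$$\begin{pmatrix}g&Yg^{-T}\\0&g^{-T}\end{pmatrix},\qquad Y=Y^T,$$
with the additional coordinates $y_{ij}$ for $i\le j$.

Compare monomials successively by:

1. the total height of their weight;
2. their *$g$-height*, where $g_{ij}$ counts $j-i$ and $y_{ij}$ counts $0$;
3. the weight giving both $g_{ij}$ and $y_{ij}$ the value $-(j-i)^2$;
4. a fixed lexicographic order.

For $I=\{i_1<\dots<i_k\}$, let $\Delta_I$ be the minor in rows $1,\dots,k$ and columns $I$. Among permutations $\sigma$, the sum $-\sum_a(a-i_{\sigma(a)})^2$ is uniquely maximized by the identity. So the leading monomials of $\Delta_I(g)$ and $\Delta_I(Y)$ are the diagonal terms
$$\prod_ag_{a,i_a}\qquad\text{and}\qquad\prod_ay_{a,i_a},\tag{2}$$
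where $g_{aa}=1$.

**Lemma 6.** *Let $w$ be a permutation in which, for each $j$, the entries $1,\dots,j$ occupy consecutive positions. Put $I_k=\{w_1,\dots,w_k\}$. Then*
$$D_w=\prod_{k=1}^{n-1}\Delta_{I_k}(g)\,\Delta_{I_k^c}(g)$$
*has leading monomial $\prod_{i<j}g_{ij}$.*

*Proof.* Fix $i<j$. By (2), the variable $g_{ij}$ occurs in the leading monomial of $\Delta_I(g)$ exactly when $I$ contains $j$ and precisely $i-1$ smaller numbers.

The sets appearing in $D_w$ are the nonempty proper prefixes and suffixes of $w$. The entry $j$ is at one end of the block formed by $1,\dots,j$. By symmetry, assume it is at the left end. Then exactly one prefix contains $j$ and precisely $i-1$ smaller numbers, and this prefix is proper. A suffix containing $j$ contains all $j-1$ smaller numbers, so it does not contribute. ∎

Both $\pi$ and the identity satisfy the hypothesis of the lemma.

### Type A

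Extremal vectors of $V_\rho$ are Cartan products of extremal vectors of the fundamental representations. Up to scalars, this gives $s=D_\pi$ and $s'=D_{\mathrm{id}}$. So (ii) holds.

### Type C

In the same way, $s$ and $s'$ are, up to scalars, the products
$$\prod_{k=1}^n\Delta_{I_k}(g)\,\Delta_{I_k}(Yg^{-T})\tag{3}$$
for $w=\pi$ and $w=\mathrm{id}$ respectively.

For $|I|=k$, the Cauchy–Binet formula and Jacobi's complementary minor identity give
$$\Delta_I(Yg^{-T})=\sum_{|J|=k}\pm\,\Delta_J(Y)\,\det g_{J^c,I^c}.$$
The summand indexed by $J$ is homogeneous of $g$-height $\sum_{i\in I^c}i-\sum_{j\in J^c}j$. This height is uniquely maximized by $J=\{n-k+1,\dots,n\}$. For that $J$, the last factor is $\Delta_{I^c}(g)\ne0$.

By (2), the leading monomial of (3) is therefore the leading monomial of $D_w$ multiplied by
$$\prod_{k=1}^n\prod_{a=1}^ky_{a,\,n-k+a}=\prod_{i\le j}y_{ij}.$$
Lemma 6 now gives (ii).

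By Proposition 5, statement 1 of Theorem 1 implies statements 2, 3 and 4.

## 5. All other groups

Let $G$ be as in Theorem 2, and put $h=\theta^\vee$. The eigenspaces of $\operatorname{ad}h$ give a grading
$$\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2,\qquad \mathfrak g_{\pm2}=\mathbb Ce_{\pm\theta}.$$
Let $K$ be the centralizer of the involution $z=\exp(\pi\sqrt{-1}\,h)$. It is connected because $G$ is simply connected.

Outside type A, exactly one simple root $\alpha_j$ is not orthogonal to $\theta$. Hence
$$\operatorname{Lie}K=\mathfrak s\oplus\mathfrak l,$$
where $\mathfrak l$ is semisimple with simple roots $\alpha_i$ for $i\ne0,j$. The adjoint action gives a surjection $K\to SO(\mathfrak s)\cong PGL_2$. Its kernel is generated by $z$ and the connected group with Lie algebra $\mathfrak l$.

### 5.1. The Klein four-group

There are strongly orthogonal roots $\delta_1,\dots,\delta_t$, with $\delta_1$ long, such that
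$$\langle\delta_i,h\rangle=1,\qquad\sum_i\delta_i^\vee=2h.\tag{4}$$
They are given as follows.

* In $G_2$, with short simple root $\alpha$ and long simple root $\beta$, take $\beta$ and $2\alpha+\beta$.
* In $B_3$, with $\theta=\varepsilon_1+\varepsilon_2$, take $\varepsilon_1\pm\varepsilon_3$ and $\varepsilon_2$.
* Every remaining system contains a $D_4$ of long roots. All long roots are conjugate, so we may assume that $\theta=\varepsilon_1+\varepsilon_2$ lies in it. Take $\varepsilon_1\pm\varepsilon_3$ and $\varepsilon_2\pm\varepsilon_4$.

Normalize $[e_{\delta_i},e_{-\delta_i}]=\delta_i^\vee$. The elements $X_i=e_{\delta_i}+e_{-\delta_i}$ are semisimple and commute. Choose a Cartan subspace $\mathfrak a\subset\mathfrak g_1\oplus\mathfrak g_{-1}$ containing them. Put $M=Z_K(\mathfrak a)$, and let $\Gamma$ be the image of $M$ in $SO(\mathfrak s)$.

**Lemma 7.** *$\Gamma$ is a Klein four-group.*

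*Proof.* The elements
$$u=\exp(\pi\sqrt{-1}\,X_1)=\delta_1^\vee(-1),\qquad u'=\exp\Big(\tfrac{\pi\sqrt{-1}}2\sum_iX_i\Big)$$
lie in $\exp\mathfrak a$, so they centralize $\mathfrak a$. The first fixes $h$ and negates $e_{\pm\theta}$. The second negates each $\delta_i^\vee$, so by (4) it negates $h$. Since $z=z^{-1}$, both commute with $z$. Thus they give two distinct involutions in $\Gamma$. It remains to show that $|\Gamma|\le4$.

Let $\operatorname{pr}$ be the Killing-orthogonal projection onto $\mathfrak s$. The group $\Gamma$ commutes with the operator $\operatorname{pr}\circ(\operatorname{ad}X_1)^4$ on $\mathfrak s$. The long roots $\theta,\delta_1$ generate an $\mathfrak{sl}_3$, in which we may write $e_\theta=E_{13}$ and $X_1=E_{12}+E_{21}$. A direct computation there shows that the operator fixes $e_{\pm\theta}$ and multiplies $h$ by $4$. So every element of $\Gamma$ sends $h$ to $\pm h$.

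Suppose $m\in M$ fixes $h$. Then $m$ preserves the grading, so it fixes the degree one component $e=\sum_i e_{\delta_i}$ of $\sum_i X_i$. By (4), the triple $(e,\,2h,\,\sum_i e_{-\delta_i})$ is an $\mathfrak{sl}_2$-triple. Hence
$$(\operatorname{ad}e)^4:\mathfrak g_{-2}\to\mathfrak g_2$$
is an isomorphism commuting with $m$. But $m$ acts on these two lines by inverse scalars, so the scalar is $\pm1$. Therefore $|\Gamma|\le4$. ∎

### 5.2. Two section rings

By the complex Iwasawa decomposition [V], there is a parabolic subgroup $P$ such that $K/M$ is an open $K$-orbit in $G/P$. The group $M$ is reductive, so this orbit is affine. Its complement is therefore the support of an effective divisor $E$.

By the Borel–Weil theorem, there is a dominant weight $\kappa$ with $H^0(G/P,\mathcal O(kE))=V_{k\kappa}$ for all $k\ge0$. The section $\psi\in V_\kappa$ defining $E$ is $K$-invariant, because $K$ is connected and semisimple. So
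$$F_k=\psi^{-k}V_{k\kappa}$$
is an increasing, exhaustive, multiplicative filtration of $\mathbb C[K/M]$ by $K$-submodules.

Define
$$Z^1_k=\{f\in\mathbb C[K/M]:\ \mathfrak lf=0,\ \ hf=-2kf,\ \ e_{-\theta}f=0\},$$
$$Z^2_k=\{f\in\mathbb C[K/M]:\ \mathfrak lf=0,\ \ hf=0,\ \ e_{-\theta}^{k+1}f=0\}.$$
These functions are fixed by the kernel of $K\to PGL_2$, so they are functions on $PGL_2/\Gamma$.

By the Peter–Weyl theorem, the lowest weight vectors of weight $-2k$ in $\mathbb C[PGL_2]$ are the binary forms of degree $2k$. The functions of weight zero are the functions on the complement of the diagonal $\Delta$ in $\mathbb P^1\times\mathbb P^1$. Among them, those killed by $e_{-\theta}^{k+1}$ form $\bigoplus_{b\le k}\operatorname{Sym}^{2b}\mathbb C^2=H^0(\mathcal O(k\Delta))$. Thus, as graded algebras,
$$\bigoplus_kZ_k^1\cong\bigoplus_k(\operatorname{Sym}^{2k}\mathbb C^2)^\Gamma,\qquad \bigoplus_kZ_k^2\cong\bigoplus_kH^0(\mathbb P^1\times\mathbb P^1,\mathcal O(k\Delta))^\Gamma.\tag{5}$$

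Both algebras are generated by finitely many homogeneous elements of positive degree. Choose $k_0\ge1$ so that $F_{k_0}$ contains all these generators. Then
$$Z^1_k,\ Z^2_k\subset F_{kk_0}\quad\text{for all }k.\tag{6}$$
Put $\mu=k_0\kappa$. Choose $a\ge1$ with $\langle\mu,\theta^\vee\rangle\le2a$ and $e_{\alpha_j}^{a+1}V_\mu=0$. Set
$$\tau_1=(a\theta,\ \mu,\ (a-1)\theta,\ 2a),\qquad\tau_2=(a\theta,\ \mu,\ a\theta,\ 2a+1).$$
Both are admissible.

Consider the conditions defining $W_{k\tau_1}$ and $W_{k\tau_2}$ inside $V_{k\mu}$.

* The weight is $-k\theta$ in the first case and $0$ in the second.
* The condition at $\alpha_j$ is automatic by the Leibniz rule, since $V_{k\mu}$ is spanned by products of $k$ vectors of $V_\mu$.
* The conditions at $\alpha_i$ for $i\ne0,j$ say that the vector is a highest weight vector for $\mathfrak l$. Its $\mathfrak l$-weight is zero, so this means that it is $\mathfrak l$-invariant.
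* The condition at $\alpha_0$ is $e_{-\theta}v=0$ in the first case and $e_{-\theta}^{k+1}v=0$ in the second.

By (6), division by $\psi^{kk_0}$ therefore identifies $W_{k\tau_1}$ with $Z_k^1$ and $W_{k\tau_2}$ with $Z_k^2$, compatibly with products.

Each involution in $PGL_2$ has trace $(-1)^k$ on $\operatorname{Sym}^{2k}\mathbb C^2$. Lemmas 4 and 7, together with (5), now give the two formulas of Theorem 2.

### 5.3. There is no convex counting rule

For $k=1,2,3$, the values of $N(k\tau_1)$ are $0,2,1$. Suppose that a convex set $Q\subset\mathbb R^d$ satisfies $\#(kQ\cap\mathbb Z^d)=N(k\tau_1)$ for all $k\ge1$.

Three noncollinear rational points of $Q$ would force quadratic growth along multiples of a common denominator. So all rational points of $Q$ lie on a line $L$. There are $x,y\in L$ with $2x$ and $3y$ integral. Then $3y-2x$ is a lattice point of $L$.

Translate this point to the origin, and identify $L\cap\mathbb Z^d$ with $\mathbb Z$. The interval $2Q\cap L$ contains two integers, so it contains an even integer. Hence $Q$ contains a lattice point. This contradicts $N(\tau_1)=0$.

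### 5.4. There is no toric degeneration

Let $X=(\mathbb P^1\times\mathbb P^1)/\Gamma$. The action is free outside a finite set, and the quotient of the free locus is the smooth locus $X^\circ$. The characters $\chi\in\widehat\Gamma\cong(\mathbb Z/2)^2$ give line bundles $L_\chi$ on $X^\circ$.

If $\chi\ne1$, then $L_\chi$ is nontrivial on every smooth ample curve of $X$ contained in $X^\circ$. Indeed, the preimage of such a curve in $\mathbb P^1\times\mathbb P^1$ is smooth and ample, hence connected. So its regular functions are constant, and no nonzero one transforms by $\chi$.

Suppose that $\mathcal X\to(T,0)$ is a toric degeneration of $X$. The scheme of isomorphisms between $X$ and the fibres has countably many components, so one of them dominates $T$. After a finite base change and shrinking $T$, we may therefore assume that the family is $X\times(T\setminus0)$ away from $0$. We may also assume that $0$ is a principal divisor.

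Let $\mathcal X^\circ$ be the locus where $\mathcal X\to T$ is smooth. Its special fibre is a principal prime divisor, so
$$\operatorname{Pic}\mathcal X^\circ\cong\operatorname{Pic}\big(X^\circ\times(T\setminus0)\big).$$
Extending the $L_\chi$ and restricting them to the special fibre gives a homomorphism
$$\widehat\Gamma\longrightarrow\operatorname{Pic}(\mathcal X_0^\circ)=\operatorname{Cl}(\mathcal X_0).$$

This homomorphism is injective. To see this, choose a relative hyperplane section whose special fibre is smooth and avoids the singular points of $\mathcal X_0$. After shrinking $T$, it is a smooth projective family of curves inside $\mathcal X^\circ$. The 2-torsion of its relative Jacobian is finite étale over $T$. For $\chi\ne1$, the section defined by $L_\chi$ is nonzero away from $0$, so it is also nonzero at $0$.

On the other hand, the class group of a projective normal toric surface is the cokernel of the two-column integer matrix whose rows are its primitive ray generators. The entries of this matrix have greatest common divisor $1$. By Smith normal form, the torsion of the cokernel is cyclic, so it cannot contain $(\mathbb Z/2)^2$. This contradiction completes the proof of Theorem 2. ∎

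## 6. Conclusion and higher genus

*Proof of Theorem 1.* Section 4 shows that statement 1 implies the other three. Statement 3 implies statement 2: flatness preserves the dimensions of graded pieces, and we take $\mathcal F$ to be the graph of the grading map over the cone of the semigroup. If statement 1 fails, Theorem 2 rules out statement 4. It also rules out statement 2, by taking $Q$ to be the slice of $\mathcal F$ over $\tau_1$. ∎

Now let $G$ be $SL_n$ or $Sp_{2n}$, and let $\Sigma$ be the semigroup from the proof of Proposition 5. Each element of $\Sigma$ has a level and three weights $\lambda,\mu,\nu^*$.

Let $\Omega$ be a connected trivalent graph with first Betti number $g$ and $m$ leaves, where $2g-2+m>0$. Order the three half-edges at each trivalent vertex. Define $\Sigma_\Omega$ to be the set of assignments of an element of $\Sigma$ to each trivalent vertex such that all levels agree and the two weights on each internal edge are dual. These conditions are linear, so $\Sigma_\Omega$ is a normal affine semigroup.

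**Corollary 8.** *The dimension of a space of conformal blocks for $G$ in genus $g$ with $m$ marked points equals the number of elements of $\Sigma_\Omega$ with the given level and leaf weights. The Cox ring of the stack of quasi-parabolic $G$-bundles on any smooth such curve degenerates to $\mathbb C[\Sigma_\Omega]$.*

As in [M1], the degeneration here is a finite chain of flat families, the first of which varies the curve.

*Proof.* By [M1, Theorem 1.1], the Cox ring degenerates to a ring of torus invariants in a tensor product of copies of $B$, one for each trivalent vertex. The degeneration preserves the level and the leaf weights. The invariants are the graded pieces that satisfy the matching conditions above.

Apply the graded degeneration of $B$ to $\mathbb C[\Sigma]$ in each factor. The torus invariants form a direct summand, so they remain flat. Their special fibre is $\mathbb C[\Sigma_\Omega]$. Comparing graded dimensions gives the counting formula. ∎
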